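\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\setenumerate{label=\textup{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\bj}{\mathbf j}
\newcommand{\bl}{\mathbf l}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}

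\title{Polynomial bounds for the true complexity of every polynomial progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x,x+P_1(y),\dots,x+P_\ell(y)$ be any polynomial progression, and let $s$ be its true complexity. We show that for all primes $p$ and all $1$-bounded functions on $\F_p$,
\[
\Big|\E_{x,y\in\F_p}f_0(x)f_1(x+P_1(y))\cdots f_\ell(x+P_\ell(y))\Big|\ll\min_i\|f_i\|_{U^{s+1}}^{c}+p^{-c},
\]
where $c>0$ and the implied constant depend only on the progression. No assumption of independence, homogeneity or low complexity is made. This answers a question of Leng. The proof uses no nilsequences, and it identifies $s$ as the largest degree of a certain kind of polynomial identity.
\end{abstract}
\maketitle

\section{Introduction}

Let $P_0=0,P_1,\dots,P_\ell\in\Z[y]$ be distinct polynomials with zero constant term, and put $\phi_i(x,y)=x+P_i(y)$. We call $\Phi=(\phi_0,\dots,\phi_\ell)$ a \emph{polynomial progression}. Its copies in subsets of $\F_p$ are counted by averages
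\[
\Lambda_\Phi(f_0,\dots,f_\ell)=\E_{x,y\in\F_p}\prod_{i=0}^{\ell}f_i(\phi_i(x,y)).
\]
The PET induction of Bergelson and Leibman \cite{BL} shows that some Gowers norm controls such an average, with good bounds.

\begin{proposition}[{\cite[Proposition 2.2]{Pel}; see also \cite{Kuc4}}]\label{prop:pet}
There are $k\ge1$ and $c>0$, depending on $\Phi$, such that $|\Lambda_\Phi(f_0,\dots,f_\ell)|\ll_\Phi\min_i\|f_i\|_{U^{k+1}}^c+p^{-c}$ for all $1$-bounded $f_i$.
\end{proposition}

This $k$ is usually far from optimal. Following Gowers and Wolf \cite{GW} and Kuca \cite{Kuc2,Kuc3}, the \emph{true complexity} of $\Phi$ is the least $s\ge0$ with the following property: for every $\eps>0$ there is $\delta>0$ such that, for large $p$ and $1$-bounded $f_i$,
\[
\min_i\|f_i\|_{U^{s+1}}\le\delta\quad\Longrightarrow\quad|\Lambda_\Phi(f_0,\dots,f_\ell)|\le\eps.
\]
For instance, $x,x+y,x+y^2$ has true complexity $0$. The progression $x,x+y,x+2y,x+y^2$ has true complexity $2$ \cite{Kuc2}, the obstruction being
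\begin{equation}\label{eq:example}
(x^2+2x)-2(x+y)^2+(x+2y)^2-2(x+y^2)=0.
\end{equation}

For systems of linear forms, Manners proved that $\delta$ can be taken to be a power of $\eps$, first for six forms in three variables \cite{Man1} and then in general \cite{Man2}. Both proofs iterate the Cauchy--Schwarz inequality.

For polynomial progressions, bounds of this strength have been confined to special families. Peluse \cite{Pel}, extending work of Bourgain and Chang \cite{BC}, treated linearly independent $P_1,\dots,P_\ell$, where $s=0$. Kuca \cite{Kuc1} treated arithmetic progressions extended by suitably independent polynomials of high degree. Other results pass through the inverse theorem for the Gowers norms and lose more than a polynomial. These include Kuca's qualitative determination of $s$ for homogeneous progressions \cite{Kuc3}, Leng's bound for $x,x+P(y),x+Q(y),x+P(y)+Q(y)$ \cite{Len}, and the work of Altman and Sawhney on transferable progressions \cite{AS}. Leng \cite{Len} raised the problem of finding an analogue of Manners' argument, with its polynomial bounds, when $s\ge1$; see also \cite[Section 4]{Pel2}.

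\begin{question}
Does Proposition \ref{prop:pet} hold with $k$ equal to the true complexity?
\end{question}

We show that it always does.

\begin{theorem}\label{thm:main}
Let $\Phi$ be a polynomial progression of true complexity $s$. There are $c,C>0$, depending only on $\Phi$, such that for all primes $p$ and all $1$-bounded $f_0,\dots,f_\ell\colon\F_p\to\mathbb C$,
\begin{equation}\label{eq:main}
|\Lambda_\Phi(f_0,\dots,f_\ell)|\le C\Big(\min_i\|f_i\|_{U^{s+1}}^c+p^{-c}\Big).
\end{equation}
\end{theorem}

The proof also describes $s$.

\begin{definition}
A \emph{relation} of $\Phi$ is a non-zero tuple of polynomials $G_0,\dots,G_\ell\in\Q[u_1,\dots,u_m]$, for some $m\ge1$, each divisible by $u_1\cdots u_m$, such that
\[
\sum_{i=0}^{\ell}G_i\big(\phi_i(x_1,y_1),\dots,\phi_i(x_m,y_m)\big)=0
\]
identically. Its \emph{degree} is $\max_i\deg G_i$.
\end{definition}

For $m=1$ these are the algebraic relations of \cite{Kuc3}, such as \eqref{eq:example}. Theorem \ref{thm:main} follows at once from the next two results. Together they show that the true complexity is the largest degree of a relation, or $0$ if there is none.

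\begin{theorem}\label{thm:pos}
If $s\ge0$ and $\Phi$ has no relation of degree greater than $s$, then \eqref{eq:main} holds.
\end{theorem}

\begin{theorem}\label{thm:neg}
If $\Phi$ has a relation of degree $k$, then its true complexity is at least $k$.
\end{theorem}

To prove Theorem \ref{thm:pos} we lower $k$ one step at a time, using dual functions as in \cite{Pel,PP}. In place of nilsequences we use \emph{characters}, which are functions whose multiplicative derivatives have lower order. These satisfy an inverse theorem with polynomial bounds, and each has a leading term, its \emph{symbol}.

The difficulty is that terms of different degrees can cancel, as in \eqref{eq:example}, so lower-order terms cannot be ignored. One would like to compare Taylor coefficients at a single point. Cauchy--Schwarz gives only a combination of Taylor coefficients at many randomly shifted points. We show that the shifts can nevertheless be set to zero. The lower-order terms then have uncontrolled coefficients, and we remove them with a signed version of the Graham--Rothschild theorem.

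\begin{remark}
We work in an ultraproduct and do not compute $c$. Also, as in the main theorem of \cite{Man2}, one norm is used for all the $f_i$. An individual $f_i$ may have smaller complexity than $\Phi$, and we do not prove a polynomial bound in terms of that smaller norm.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec:prelim} fixes the asymptotic language, and Section \ref{sec:symbols} develops the calculus of symbols. Theorem \ref{thm:pos} is proved in Section \ref{sec:main} and Theorem \ref{thm:neg} in Section \ref{sec:neg}.

\subsection{Notation}
Norms and inner products use uniform probability measures. We write $T_cf(x)=f(x+c)$, $e(x)=\exp(2\pi ix)$, $e_p(x)=e(x/p)$ and $t^S=\prod_{a\in S}t_a$. For a sign $\epsilon$, $f^\epsilon$ means $f$ or $\bar f$. The box norm on a product of $n$ spaces is $\|\cdot\|_\square$. Tensor products are over $\Q$.

\section{Preliminaries concerning large correlations}\label{sec:prelim}

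Suppose Theorem \ref{thm:pos} fails. For each $N\ge2$ take a counterexample to \eqref{eq:main} with $C=N$ and $c=1/N$, and put $K=2/|\Lambda_\Phi|$. Then $K\ge2$, and both $1/p$ and $\min_i\|f_i\|_{U^{s+1}}$ are at most $K^{-N}$. Pass to an ultraproduct over $N$. The fields $\F_p$ become a field $F$ of characteristic zero. Until Section \ref{sec:neg}, vector spaces are $F^d$ with $d$ standard, and complex-valued functions and families of them are internal.

A number is \emph{moderate} if its modulus is at most $K^C$ for some standard $C$. It is \emph{large} if its modulus is at least $K^{-C}$ for some standard $C$, and \emph{negligible} otherwise. Thus $1/p$ is negligible. \emph{All complex-valued functions are assumed to take moderate values.} A function is \emph{non-negligible} if its $L^2$ norm is large. Two functions \emph{correlate} if their inner product is large, and a function correlates with a class if it correlates with a member. A \emph{dense} set is an internal set of large density.

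By countable saturation, if all numbers in an internal family are large, or all are moderate, then one exponent $C$ serves for all of them. We use this, and the pigeonhole principle, without comment.

Say that $U^{k+1}$ \emph{controls} $\Phi$ if every $\|f_i\|_{U^{k+1}}$ is large whenever $\Lambda_\Phi(f_0,\dots,f_\ell)$ is large. We will reach a contradiction by showing that $U^{s+1}$ controls $\Phi$.

We need the standard Cauchy--Schwarz complexity bound.

\begin{lemma}[\cite{GT,GW}]\label{lem:cs}
Let $L_0,\dots,L_r$ be linear forms with integer coefficients. Suppose $L_1,\dots,L_r$ can be covered by $m+1$ classes, none of which has $L_0$ in its span. If $\E_{x\in X^d}\prod_ib_i(L_i(x))$ is large, then so is $\|b_0\|_{U^{m+1}(X)}$.
\end{lemma}

\begin{definition}
An internal set $\cG$ of $1$-bounded functions \emph{generates} the class of those $f$ which, for every standard $j$, lie within $K^{-j}$ in $L^\infty$ of a moderate multiple of the convex hull of $\cG$.
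\begin{itemize}
\item On $X_1\times\dots\times X_n$, the class $\cC$ is generated by products $b_1\cdots b_n$, where $b_a$ is $1$-bounded and independent of the $a$th variable.
\item On $X$, the class $\cN_m=\cN_m(X)$ is generated by the functions
\begin{equation}\label{eq:dual}
x\mapsto\E_{h\in X^{m+1}}\prod_{\omega\in\{0,1\}^{m+1}\setminus\{0\}}b_\omega(x+\omega\cdot h),\qquad\|b_\omega\|_\infty\le1.
\end{equation}
\end{itemize}
\end{definition}

The uniform norm is used so that we may restrict to subvarieties. Members of $\cN_0$ are constant up to a negligible error.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item Both classes are algebras, closed under translation, conjugation and internal averages.
\item A function $f$ correlates with $\cC$ if and only if $\|f\|_\square$ is large, and with $\cN_m$ if and only if $\|f\|_{U^{m+1}}$ is large.
\item The classes $\cN_m$ increase with $m$ and are preserved by composition with affine maps. Also $\cN_{n-1}(X_1\times\dots\times X_n)\subseteq\cC$.
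\item If $n\ge2$ and every section $f(\cdot,z)$, $z\in X_n$, lies in $\cC$, then $f\in\cC$.
\item Suppose every function correlating with $b$ has large $U^{m+1}$ norm. Then $b$ is within $K^{-j}$ of $\cN_m$ in $L^1$, for every $j$. Consequently $\E_h(T_hb)\psi_h\in\cN_m$ for any family $\psi_h\in\cN_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
A product of two functions \eqref{eq:dual} is an average of such functions: write the second variable as $h+h'$. This and saturation give (i). Part (ii) is the Gowers--Cauchy--Schwarz inequality.

In (iii), the first claim follows by taking some $b_\omega$ equal to $1$. For an affine map with linear part $A$, write $h_a=h_a^0+Ah_a'$ and fix $h^0$. For the inclusion, subtract the $a$th component of $x$ from $h_a$. Then $x+\omega\cdot h$ is independent of that component when $\omega_a=1$.

For (iv), write the approximations to all the sections as averages over one probability space.

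Suppose the first claim of (v) fails for some $j$. By overspill, $b$ is at distance more than $K^{-j}$ from $M\operatorname{conv}\cG$ for some $M$ which is not moderate. The Hahn--Banach theorem gives a $1$-bounded $g$ with
\[
\operatorname{Re}\langle b,g\rangle\ge K^{-j}+M\sup_{D\in\cG}|\langle D,g\rangle|.
\]
So $g$ correlates with $b$ and has negligible $U^{m+1}$ norm, a contradiction. Finally, an $L^1$ error in $b$ causes an $L^\infty$ error in $\E_h(T_hb)\psi_h$ which is larger only by a moderate factor.
\end{proof}

\section{A formalism of symbols}\label{sec:symbols}

The notions in this section are analogues, with polynomial bounds, of Szegedy's higher-order characters \cite{Sze} and of the symbols of Green, Tao and Ziegler \cite{GTZ}.

\subsection{Symbols}
Let $\cA$ be $\cC$ or $\cN_{m-1}$. Write $\psi\sim\chi$ if $\psi\,\ov{T_c\chi}\in\cA$ for all $c$. An \emph{eigenfunction} is a non-negligible $\chi$ with $\chi\sim\chi$. Its \emph{symbol} is the class $[\chi]=\{\psi:\psi\sim\chi\}$. This is an $\cA$-module, closed under translations and averages.

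\begin{lemma}\label{lem:group}
Every non-negligible member of a symbol is an eigenfunction with that symbol. The symbols form an abelian group with zero $\cA$, in which $\sigma+\sigma'$ contains all products of a member of $\sigma$ and a member of $\sigma'$, and $-\sigma$ is the conjugate of $\sigma$. If members of two symbols correlate, the symbols are equal.
\end{lemma}

\begin{proof}
The pointwise identity
\begin{equation}\label{eq:unit}
1=\|\chi\|_2^{-2}\,\E_c\,\ov{T_c\chi}\,T_c\chi
\end{equation}
shows that $\psi\sim\chi\sim\psi'$ implies $\psi\sim\psi'$ when $\chi$ is non-negligible. This proves the first claim. It also shows that $\chi T_c\chi'$ is non-negligible for some $c$, and we define $[\chi]+[\chi']$ to be its symbol. If an eigenfunction $\chi$ has large mean, then $\chi\,\ov{\E\chi}=\E_c\chi\ov{T_c\chi}\in\cA$, so $[\chi]=0$. Apply this to $\psi\ov{\psi'}$ for the last claim.
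\end{proof}

For $\cA=\cN_{m-1}(X)$ we call the group $\cS_m(X)$, and its eigenfunctions \emph{characters of order $m$}. For $\cA=\cC$ we call it $\cM(X_1,\dots,X_n)$, and we put $\cM_n=\cM(F,\dots,F)$. By Lemma \ref{lem:alg}(iii) there is a homomorphism
\begin{equation}\label{eq:StoM}
\cS_n(X_1\times\dots\times X_n)\to\cM(X_1,\dots,X_n).
\end{equation}

A family of symbols always means one represented by an internal family of eigenfunctions. By \eqref{eq:unit}, $f$ correlates with $[\chi]$ exactly when $\max_c\|f\ov{T_c\chi}\|$ is large, where the norm is $\|\cdot\|_\square$ or $\|\cdot\|_{U^m}$. So saturation applies to correlation with symbols and to equality of symbols, and witnesses can be chosen internally.

If $A\colon X'\to X$ is affine and $\sigma\in\cS_m(X)$, the functions $\psi\circ A$ with $\psi\in\sigma$ lie in one symbol $A^*\sigma$. One of them is non-negligible, by \eqref{eq:unit}. This gives a functorial homomorphism which depends only on the linear part of $A$.

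For $\cM$ more maps are allowed. A \emph{substitution} is a map $Z\colon Y_1\times\dots\times Y_n\to X_1\times\dots\times X_j$, together with a partition of $[n]$ into non-empty sets $S_1,\dots,S_j$, such that $Z_l$ is a multi-affine function of the variables indexed by $S_l$. The \emph{leading part} of $Z_l$ is its component that is linear in each of these variables.

\begin{lemma}\label{lem:subst}
Composition with a substitution $Z$ induces a functorial homomorphism $Z^*$ between the groups $\cM$. It depends only on the leading parts of $Z$.
\end{lemma}

\begin{proof}
Translations preserve leading parts. So it suffices to show that $(b\circ Z)\ov{(b'\circ Z')}\in\cC$ when $b,b'$ lie in one symbol and $Z,Z'$ have the same leading parts. By \eqref{eq:unit} we may change one term at a time. Thus assume that $c=Z'-Z$ is non-zero only in coordinate $l$, and depends only on the variables in $S_l\setminus\{a\}$ for some $a\in S_l$.

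Approximate the functions $b\ov{T_cb'}$ by averages of products $b_1\cdots b_j$ over a common probability space. After substitution, $b_l$ is independent of the $a$th variable, and each other $b_{l'}$ is independent of the variables in $S_{l'}$.
\end{proof}

\subsection{Multilinear symbols}
Let $R_n=F^{\otimes n}$. Write $\lambda_{(a)}$ for $\lambda\in F$ placed in the $a$th factor, and $I_{ab}$ for the ideal generated by all $\lambda_{(a)}-\lambda_{(b)}$. A surjection $\pi\colon[n]\to[j]$ gives a substitution $t\mapsto(t^{\pi^{-1}(l)})_{l}$, and hence a map $\pi^*\colon\cM_j\to\cM_n$. It also gives a ring homomorphism $\pi_*\colon R_n\to R_j$, with $\lambda_{(a)}\mapsto\lambda_{(\pi(a))}$.

Call a function \emph{tame} if its Fourier transform in each single variable has moderate $\ell^1$ norm, for all values of the other variables. For any $b$ on $X_1\times\dots\times X_n$, the function
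\[
\square b(z)=\E_y\prod_{\omega\in\{0,1\}^n}b^{(-1)^{n-|\omega|}}(y_1+\omega_1z_1,\dots,y_n+\omega_nz_n)
\]
is tame, being an average of convolutions in each variable.

\begin{lemma}\label{lem:module}
\begin{enumerate}
\item If $b$ is an eigenfunction for $\cC$, then $\square b$ is a non-negligible member of $[b]$.
\item Scaling the variables makes $\cM(X_1,\dots,X_n)$ an $R_n$-module. For $\gamma\in\cM_j$ we have $u\pi^*\gamma=\pi^*(\pi_*(u)\gamma)$.
\item Each $\pi^*$ is injective.
\item Suppose surjections $\pi,\pi'$ differ only at $a$, and $I_{\pi(a)\pi'(a)}\gamma=0$. Then $\pi^*\gamma=\pi'^*\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) All factors but one lie in $\cC$. Moreover $\|\square b\|_2^2=\E_c\|b\ov{T_cb}\|_\square^{2^n}$ is large, since $b\ov{T_cb}$ is a non-negligible member of $\cC$ for a dense set of $c$.

(ii) Take a tame non-negligible $\theta\in\gamma$. Its $U^2$ norm in the first variable is large on average. So for some $x$ the function
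\[
((y,y'),z)\mapsto\theta(x+y+y',z)\ov{\theta(x+y,z)\theta(x+y',z)}\theta(x,z)
\]
has large mean, and hence symbol zero. Pulling back by $(y,y')=(\lambda t,\lambda't)$ shows that scaling the first variable by $\lambda$ is additive in $\lambda$. The other variables are the same, and the formula is immediate.

(iii) It suffices to treat the merging of two variables. Let $\gamma=[b]$ and suppose $b(t_0t_1,\cdot)\in\cC$. This function has large box norm. So $b(t_0t_1,\cdot)\ov{b(t_0't_1,\cdot)}$ has large box norm for some fixed $t_0\ne t_0'$. Then the unit $(t_0-t_0')_{(1)}$ kills $\gamma$.

(iv) Let $b,b'\in\gamma$. On fixing $t_a=\lambda$, the function $(b\circ\pi)\ov{(b'\circ\pi')}$ lies in a pullback of $(\lambda_{(\pi(a))}-\lambda_{(\pi'(a))})\gamma=0$. So it lies in $\cC$ by Lemma \ref{lem:alg}(iv), and it is non-negligible for suitable $b,b'$.
\end{proof}

We also record a consequence of \eqref{eq:unit} and Lemma \ref{lem:alg}(iv), for $n\ge2$:
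\begin{equation}\label{eq:const}
\text{if all sections $f(\cdot,z)$, $z\in X_n$, lie in the same symbol, then $f\in\cC$.}
\end{equation}

The next proof adapts Gowers' use of the Balog--Szemer\'edi theorem \cite{Gow}.

\begin{proposition}\label{prop:box}
If $G$ correlates with a tame $\theta$ on $X_1\times\dots\times X_n$, then $G$ and $\theta$ correlate with a common symbol. For a family of such pairs, the symbols can be chosen as a family. Moreover, if $n\ge2$, every symbol has a non-negligible member each of whose sections at $z\in X_n$ is zero or an eigenfunction.
\end{proposition}

\begin{proof}
We induct on $n$. All choices below are internal once exponents are fixed, so we suppress the parameter of the family. For $n=1$, only moderately many frequencies contribute significantly to $\sum\hat G\ov{\hat\theta}$. So $G$ and $\theta$ have a common large Fourier coefficient.

Let $n\ge2$. For $z$ in a dense set $H\subseteq X_n$, induction gives a symbol $g(z)$ and members $\psi_z,\psi_z'$ such that $\langle G(\cdot,z),\psi_z\rangle$ and $\langle\theta(\cdot,z),\psi'_z\rangle$ are large and positive. The function $1_H(z)\psi'_z$ correlates with $\theta$, so its $U^2$ norm in $z$ is large on average. By Lemma \ref{lem:group},
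\[
g(z+h)-g(z)=g(z'+h)-g(z')
\]
for a dense set of $(z,z',h)$. Choose the best $z'$ for each $h$. This gives symbols $\rho(h)$ and a dense bipartite graph on $H\times H$ whose edges $(z,w)$ satisfy $g(w)-g(z)=\rho(w-z)$.

By the path lemmas of \cite[Section 6.4]{TV}, there is a dense set $H'$ of left vertices, any two of which are joined by a dense set of paths of length four. Fix $c\in X_n$. Whenever $z,z+c\in H'$, there is a dense set $J_z$ of $h\in X_n^3$ with
\[
g(z+c)-g(z)=\rho(h_1)-\rho(h_2)+\rho(h_3)-\rho(h_1-h_2+h_3-c).
\]
Put $\Psi=1_{H'}(z)\psi_z$ and $\Psi'=1_{H'}(z)\psi_z'$. For any $c'$, write $\ov\Psi\,T_{(c',c)}\Psi$ as an average over $h$, by inserting $1_{J_z}(h)$ divided by the density of $J_z$. For fixed $h$, all sections of the integrand lie in one symbol. So $\Psi\sim\Psi$ by \eqref{eq:const}, and in the same way $\Psi'\sim\Psi$. Both $G$ and $\theta$ correlate with $[\Psi]$.

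For the last claim, take $G=\theta$ to be a tame non-negligible member of the given symbol. Then $\Psi$ is the required member.
\end{proof}

The following lemma reflects the fact that $\F_p$ has no derivations.

\begin{lemma}\label{lem:rigid}
If $\gamma\in\cM_n$ and $I_{ab}^2\gamma=0$, then $I_{ab}\gamma=0$.
\end{lemma}

\begin{proof}
Take $(a,b)=(1,2)$ and write $\lambda^\circ=\lambda_{(1)}-\lambda_{(2)}$.

Let $n=2$. We claim that any $\delta$ with $I_{12}\delta=0$ equals $[e_p(\alpha t_1t_2)]$ for a unique $\alpha\in F$. By Proposition \ref{prop:box}, applied also to the sections, $\delta$ contains a function $b(t_1,t)=1_H(t)e_p(\xi(t)t_1)$ with $H$ dense. The function $b(\lambda t_1,t)\ov{b(t_1,\lambda t+c)}$ lies in $\cC$, so it has large box norm for a dense set of $(\lambda,c)$. Thus
\[
\xi(\lambda t+c)-\xi(\lambda t'+c)=\lambda(\xi(t)-\xi(t'))
\]
for a dense set of $(\lambda,c,t,t')$. Fixing $t\ne t'$ and then $\lambda t'+c$, we see that $\xi$ is affine on a dense set. This gives $\alpha$. It is unique because $\|e_p(\alpha t_1t_2)\|_\square=p^{-1/4}$ for $\alpha\ne0$.

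Hence $\lambda^\circ\gamma=[e_p(\alpha(\lambda)t_1t_2)]$ for every $\lambda$. The map $\alpha\colon F\to F$ is additive. It is also internal, since $\alpha(\lambda)$ can be found by maximizing a box norm. Additive maps on $\F_p$ are linear, so $\alpha(\lambda)=\lambda\alpha(1)=0$.

Now let $n\ge3$. Take $\Psi\in\gamma$ as in Proposition \ref{prop:box}, with sections of symbol $g(z)\in\cM_{n-1}$ for $z$ in a dense set $H$. For a sum $u=\sum u_\beta\in R_{n-1}$ of pure tensors, put
\[
\Psi_u(t,z)=\prod_\beta\Psi(u_\beta t+w_\beta,z).
\]
This lies in $u\gamma$, and its sections lie in $ug(z)$. Given a dense $H'\subseteq H$, we can choose the $w_\beta$ so that $1_{H'}\Psi_u$ is non-negligible. If $u\gamma=0$, expanding the box norm gives $u(g(z)-g(z'))=0$ for a dense set of pairs. Conversely, if $ug$ is constant on a dense set, then $u\gamma=0$ by \eqref{eq:const}.

Apply the first statement to every $u=\lambda^\circ\mu^\circ$. We find $z'$ and a dense set of $z$ such that $\delta=g(z)-g(z')$ is killed by $\lambda^\circ\mu^\circ$ for a dense set of $(\lambda,\mu)$. For any $\delta'$, the set $\{\mu:\mu^\circ\delta'=0\}$ is a subfield of $F$. A subfield containing a dense set $S$ is all of $F$, since every element is a ratio of two elements of $S-S$. Using this twice gives $I_{12}^2\delta=0$, so $I_{12}\delta=0$ by induction. Each $\lambda^\circ g$ is therefore constant on a dense set, and $\lambda^\circ\gamma=0$.
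\end{proof}

\subsection{Characters}

\begin{proposition}\label{prop:char}
Let $m\ge1$.
\begin{enumerate}
\item Characters of order $m$ lie in $\cN_m$.
\item If $\|f\|_{U^{m+1}}$ is large, then $f$ correlates with a character of order $m$.
\item Let $\nu$ be a complex measure on $X$ of moderate total variation. If $\nu(\psi)$ is large for some $\psi\in\cN_m$, then $\nu(\chi)$ is large for some character $\chi$ of order $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $g$ correlates with a character $\chi$, then $g\ov{T_cg}$ correlates with $\cN_{m-1}$ for a dense set of $c$. So $\|g\|_{U^{m+1}}$ is large. Now apply Lemma \ref{lem:alg}(v) to $\chi=\|\chi\|_2^{-2}\E_c(T_c\chi)(\chi\ov{T_c\chi})$.

(ii) Let $b(h)=f(h_1+\dots+h_m)$. Then $\|\square b\|_2^2=\|f\|_{U^{m+1}}^{2^{m+1}}$. By Proposition \ref{prop:box}, $\square b$ correlates with a symbol in $\cM(X,\dots,X)$. Hence $b$ correlates with an eigenfunction $\Psi$, and $f$ correlates with
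\[
\chi_0(x)=\E[\Psi(h)\mid h_1+\dots+h_m=x].
\]
The function $\chi_0\ov{T_c\chi_0}$ is the same conditional expectation of $\E_{c_1+\dots+c_m=c}\Psi\ov{T_{(c_1,\dots,c_m)}\Psi}\in\cC$. So anything correlating with it has large $U^m$ norm.

By Lemma \ref{lem:alg}(v), choose $\psi_h\in\cN_{m-1}$ so close in $L^1$ to $\chi_0\ov{T_h\chi_0}$ that $\chi=\E_h(T_h\chi_0)\psi_h$ still correlates with $f$. The same lemma shows that
\[
\chi\ov{T_c\chi}=\E_{h'}\E_h\,T_h\big(\chi_0\ov{T_{c+h'}\chi_0}\big)\,\psi_h\ov{T_c\psi_{h+h'}}\in\cN_{m-1}.
\]

(iii) We may assume $\psi$ has the form \eqref{eq:dual}. Fix $\omega$, and suppose $\omega_1=1$. The other vertices $\omega'$ are covered by the $m+1$ hyperplanes $\omega'_a=0$ (for $\omega_a=1$) and $\omega_a'=\omega_1'$ (for $\omega_a=0$), none of which contains $\omega$. By Lemma \ref{lem:cs}, applied for fixed $x$, $\nu(\psi)$ can be large only if $\|b_\omega\|_{U^{m+1}}$ is.

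Write $\nu(\psi)=\langle b_\omega,D\rangle$. Then $D$ is moderate and non-negligible. Substituting $D$ for $b_\omega$ shows that $\|D\|_{U^{m+1}}$ is large, so by (ii) we can replace $b_\omega$ by a character. Do this for each $\omega$ and then fix $h$. We obtain a member of a symbol on which $\nu$ is large. If it is negligible, add a small multiple of a non-negligible member.
\end{proof}

For $\sigma\in\cS_m(X)$ and linear maps $A_1,\dots,A_m\colon X'\to X$, put
\[
\sigma(A_1,\dots,A_m)=\sum_{\omega\in\{0,1\}^m}(-1)^{m-|\omega|}(\omega\cdot A)^*\sigma\in\cS_m(X').
\]

\begin{lemma}\label{lem:polar}
The group $\cS_m(X)$ is a $\Q$-vector space. The expression $\sigma(A_1,\dots,A_m)$ is symmetric and $\Q$-multilinear, and $\sigma(A,\dots,A)=m!A^*\sigma$. The homomorphism
\[
B\colon\cS_m(X)\to\cM(X,\dots,X),\qquad[\chi]\mapsto[\chi(h_1+\dots+h_m)]
\]
is injective, and $B(\sigma)$ is the image of $\sigma(h_1,\dots,h_m)$ under \eqref{eq:StoM}.
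\end{lemma}

\begin{proof}
If $B([\chi])=0$, then $\|\chi\|_{U^m}$ is large, so $[\chi]=0$. The last claim holds because all but one of the terms in $\sigma(h_1,\dots,h_m)$ miss a variable. In particular $\cS_m(X)$ is torsion-free.

By Proposition \ref{prop:char}(i), $\|\chi\|_{U^{m+1}}$ is large. So the product defining this norm has symbol zero on $X^{m+2}$. Pulling back, $A\mapsto A^*\sigma$ is a polynomial map of abelian groups of degree at most $m$. Its $m$th difference is therefore symmetric and multi-additive. It follows that $m!\sigma$ and $\sigma(\mathrm{id},\dots,\mathrm{id})$ have the same image under $B$, so they are equal. Dividing one argument by an integer gives divisibility.
\end{proof}

\begin{lemma}\label{lem:pullback}
Let $\psi\in\cN_m(X)$ and let $P\colon X'\to X$ be polynomial of degree at most $d$. If $f$ correlates with $\psi\circ P$, then $\|f\|_{U^M}$ is large for some $M=M(m,d)$.
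\end{lemma}

\begin{proof}
Induct on $m$, the case $m=0$ being trivial. By Proposition \ref{prop:char}(iii), assume $\psi$ is a character. Let $r=md+1$, and let $H$ be the space of maps $\omega\mapsto x_\omega$ from $\{0,1\}^r$ to $X$ of degree at most $d$. By Lemma \ref{lem:polar}, $\prod_\omega\psi^{(-1)^{|\omega|}}(x_\omega)$ lies in the zero symbol $\cN_{m-1}(H)$.

As $\|f\,\ov{\psi\circ P}\|_{U^r}$ is large, the function $(x,h)\mapsto\prod_\omega f^{(-1)^{|\omega|}}(x+\omega\cdot h)$ correlates with a polynomial pullback of this element. By induction it has a large Gowers norm. That norm is an average of $f$ over pairwise independent linear forms, so Lemma \ref{lem:cs} applies.
\end{proof}

\section{The argument for Theorem \ref{thm:pos}}\label{sec:main}

We first state the linear relations that symbols must satisfy and deduce the theorem from them. The relations themselves are proved in Sections \ref{sec:zero} and \ref{sec:build}.

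\subsection{Relations along arcs}
An \emph{arc} is a map $v(t)=\sum_{\emptyset\ne S\subseteq[n]}w_St^S$ with $w_S\in\Q^2$. Let $\phi_{i,S}(v)$ be the coefficient of $t^S$ in $\phi_i(v(t))$. Given finitely many arcs $v$ with weights $c_v\in\Q$, and a partition $\pi$ of $[n]$, put
\[
\kappa_{i,\pi}=\sum_vc_v\prod_{S\in\pi}\phi_{i,S}(v).
\]
We regard a partition as a surjection by labelling its blocks in any way.

\begin{proposition}\label{prop:key}
Let $\chi_0,\dots,\chi_\ell$ be characters of order $k$ on $F$ with $\Lambda_\Phi(\chi_0,\dots,\chi_\ell)$ large, and let $B_i=B([\chi_i])\in\cM_k$. Let $u\in R_n$. Suppose that for all $i$ and all $\pi$ with fewer than $k$ blocks, either $\kappa_{i,\pi}=0$ or $\pi_*u=0$. Then
\[
u\sum_i\sum_{|\pi|=k}\kappa_{i,\pi}\,\pi^*B_i=0.
\]
\end{proposition}

To choose the weights we need a combinatorial lemma. A \emph{mean} on a finite set is a rational signed measure of total mass $1$.

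\begin{lemma}\label{lem:ramsey}
For every $r_0$ there are $n_0\ge r_0$ and means $\nu_r$, $1\le r\le r_0$, on the partitions of $[n_0]$ into $r$ blocks, with the following property. Order blocks by their least elements. Then merging blocks according to any fixed partition of $[r]$ into $j$ classes carries $\nu_r$ to $\nu_j$.
\end{lemma}

\begin{proof}
We follow the usual induction for the Graham--Rothschild theorem \cite{GR}, with a polynomial identity in place of the pigeonhole principle.

For a finite non-empty alphabet $A$, let $W_A(N,m)$ be the set of words of length $N$ in $A$ and $m$ parameters, in which all the parameters appear and first appear in order. Substituting for the parameters gives an associative product $W_A(N,m)\times W_A(m,j)\to W_A(N,j)$, which we extend bilinearly. We claim that for all $A,j,m$ there is a mean $\nu$ on some $W_A(N,m)$ such that $\nu w$ is independent of $w\in W_A(m,j)$.

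For $j=0$ and $m=1$, consider the polynomial
\begin{equation}\label{eq:hj}
\prod_{a\in A}x_a-\prod_{a\in A}(x_a-x).
\end{equation}
Every monomial contains $x$, the coefficients sum to $1$, and each substitution $x=x_a$ gives the same result. Spread each coefficient uniformly over the words with the corresponding letter counts. For $j=0$ and general $m$, concatenate $m$ copies of this mean.

To pass from $j$ to $j+1$ we take $\nu=\mu\mu'\mu''$, choosing the factors from right to left. The \emph{prefix} of a word is the part before its first parameter.

First, we want $\mu''$ on $W_A(m',m)$ such that the first position of parameter $l$ has a law independent of $l$. Take \eqref{eq:hj} with variables $x_a=X^a$, $1\le a\le m$. Give the coefficient of $X^ex^d$ to the word with its parameters at positions $e+d,\dots,e+md$ and a fixed letter elsewhere. The substitutions $x=X^l$ give the required property.

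Second, let $\mu'$ on $W_A(M,m')$ be the concatenated mean from the case $j=0$. The law of the prefix of $\mu'w$ depends only on the length of the prefix of $w$.

Third, we want $\mu$ such that $\mu w$ depends only on the prefix of $w\in W_A(M,j+1)$. Take $\mu=\mu_1\cdots\mu_M$. Here $\mu_l$ begins with the first $l$ parameters. It continues with a mean given by the claim for $j$, over the alphabet consisting of $A$ and the $l$th parameter. If $w$ has its first parameter in position $l$, then $\mu_{l+1}\cdots\mu_M$ preserves its first $l$ letters, and $\mu_l$ removes the dependence on the rest. This proves the claim.

A product of such means gives one $\nu$ on $W_A(n_0-1,r_0-1)$ which works for all $j$. When $|A|=1$, the set $W_A(N,r-1)$ is the set of partitions of $\{0,\dots,N\}$ into $r$ blocks, and substitution is merging. Put $\nu_r=\nu w$ for any $w\in W_A(r_0-1,r-1)$.
\end{proof}

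\begin{proposition}\label{prop:vanish}
Suppose $\Phi$ has no relation of degree $k\ge1$. If $\chi_0,\dots,\chi_\ell$ are characters of order $k$ and $\Lambda_\Phi(\chi_0,\dots,\chi_\ell)$ is large, then every $\chi_i$ lies in $\cN_{k-1}$.
\end{proposition}

\begin{proof}
Suppose $B_{i_0}\ne0$. For a graph $\Gamma$ on $[k]$ let $I_\Gamma=\prod_{ab\in\Gamma}I_{ab}$, and choose $\Gamma$ maximal with $I_\Gamma B_{i_0}\ne0$. Lemma \ref{lem:rigid} allows repeated factors to be removed, so
\begin{equation}\label{eq:nonzero}
I_\Gamma^NB_{i_0}\ne0\quad\text{for all }N.
\end{equation}
Thus $ab\notin\Gamma$ if and only if $I_{ab}I_\Gamma B_{i_0}=0$. Since $I_{ac}\subseteq I_{ab}+I_{bc}$, non-adjacency is an equivalence relation. Call its classes colours, and let their sizes be $\bj=(j_1,\dots,j_m)$.

Let $z_1,\dots,z_m$ be variables in the plane. As there is no relation of degree $k$, there is a linear functional $L$ on $\Q[z_1,\dots,z_m]$ with
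\begin{equation}\label{eq:L}
L\Big(\prod_{c=1}^m\frac{\phi_i(z_c)^{j_c'}}{j_c'!}\Big)=1_{i=i_0,\ \bj'=\bj}
\qquad\text{whenever all $j_c'\ge1$ and }\textstyle\sum_c j_c'\le k.
\end{equation}
Put $r_0=1+k\max_i\deg\phi_i$. We may take $L$ to be a rational combination of functionals $\bigotimes_c\partial_{w_{c,1}}\cdots\partial_{w_{c,r_c}}|_{z_c=0}$, with $1\le r_c\le r_0$ and $w_{c,l}\in\Q^2$.

Apply Lemma \ref{lem:ramsey}, and let $[n]$ consist of one copy of $[n_0]$ for each colour. For each functional in this combination take the arcs
\[
v(t)=\sum_c\sum_{l\le r_c}w_{c,l}\,t^{S_{c,l}},
\]
where $(S_{c,l})_l$ is a partition of the $c$th copy, weighted by $\nu_{r_c}$. Since $\phi_i(0)=0$,
\[
\partial_{w_1}\cdots\partial_{w_r}\frac{\phi_i^j}{j!}(0)=\sum_{\rho}\prod_{J\in\rho}\Big(\prod_{l\in J}\partial_{w_l}\Big)\phi_i(0),
\]
where $\rho$ runs over the partitions of $[r]$ into $j$ classes. Suppose $\pi$ has at most $k$ blocks and is a union of partitions $\pi_c$ of the copies. Then Lemma \ref{lem:ramsey} and \eqref{eq:L} give
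\[
\kappa_{i,\pi}=1_{i=i_0}\prod_c1_{|\pi_c|=j_c}\,\nu_{j_c}(\pi_c).
\]
Let $\mathfrak J\subseteq R_n$ be the product of the $I_{ab}$ with $a,b$ of different colours. If some block of $\pi$ meets two colours, then $\pi_*\mathfrak J=0$. So Proposition \ref{prop:key} gives
\begin{equation}\label{eq:mean}
\mathfrak J\sum_\pi\nu(\pi)\,\pi^*B_{i_0}=0
\end{equation}
for a mean $\nu$ on the colour-preserving surjections $\pi\colon[n]\to[k]$. Here we used the symmetry of $B_{i_0}$ to label the blocks.

Let two such surjections $\pi,\pi'$ differ only at $a$. Let $\mathfrak J'$ be defined like $\mathfrak J$, in the tensor product with the $a$th factor omitted. For $u\in\mathfrak J'$ we have $\pi_*u=\pi'_*u\in I_\Gamma$, so $u\pi^*B_{i_0}=u\pi'^*B_{i_0}$ by Lemma \ref{lem:module}(ii) and (iv). The same then holds for $u\in\mathfrak J\subseteq\mathfrak J'R_n$.

Since $n_0>k$, such moves connect all colour-preserving surjections. Hence \eqref{eq:mean} says that $\mathfrak J\pi^*B_{i_0}=0$ for each of them. But $\pi^*$ is injective and $\pi_*\mathfrak J$ contains a power of $I_\Gamma$. This contradicts \eqref{eq:nonzero}. So every $B_i$ is zero, and Lemma \ref{lem:polar} finishes the proof.
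\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos}]
By Proposition \ref{prop:pet}, some $U^{k+1}$ controls $\Phi$. It suffices to show that $U^k$ does too if $k>s$.

Let $\Lambda_\Phi(f_0,\dots,f_\ell)$ be large and fix $i_0$. For $i\ne i_0$, write this average as $\langle f_i,D_i\rangle$. Substituting $D_i$ for $f_i$ shows that $\|D_i\|_{U^{k+1}}$ is large. By Proposition \ref{prop:char}(ii), we can replace $f_i$ by a character $\chi_i$ of order $k$ and keep the average large. Do this for each $i\ne i_0$ in turn.

Now $f_{i_0}$ correlates with
\[
\chi_{i_0}(x):=\E_y\prod_{i\ne i_0}\ov{\chi_i(x+P_i(y)-P_{i_0}(y))}.
\]
This is a non-negligible member of $-\sum_{i\ne i_0}[\chi_i]$, so it is a character. Moreover $\Lambda_\Phi(\chi_0,\dots,\chi_\ell)=\|\chi_{i_0}\|_2^2$ is large. By Proposition \ref{prop:vanish}, $\chi_{i_0}\in\cN_{k-1}$, and so $\|f_{i_0}\|_{U^k}$ is large.
\end{proof}

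\subsection{Setting a parameter to zero}\label{sec:zero}
Our Cauchy--Schwarz argument will give an identity for a dense set of values of a parameter $\tau$, whereas we need it at $\tau=0$. This subsection justifies that specialization.

Let $E\subseteq F$ be dense and let $g\colon E\to\cM_n$ be a family of symbols. A function $\theta$ on $F\times F^n$ \emph{carries} $g$ if $\theta(\tau,\cdot)$ correlates with $g(\tau)$ for every $\tau\in E$. We say $g$ has \emph{degree at most $j$} if a member of $\cN_{n+j}$ carries it.

Degree at most $-1$ forces $g=0$, by Lemma \ref{lem:alg}(iii). If $j\ge0$, then after shrinking $E$ to a dense subset, $g$ is carried by a character of order $n+j$. To see this, assemble the witnesses in $g(\tau)$, with suitable phases, into one function and apply Proposition \ref{prop:char}(ii).

\begin{lemma}\label{lem:comb}
Let $j\ge0$, and let $g$ be carried by a character $\theta$ of order $n+j$. Let
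\[
g'(\tau)=\sum_\alpha u_\alpha\,g(\lambda_\alpha\tau+c_\alpha),\qquad u_\alpha\in R_n,\ \lambda_\alpha\in\Z,\ c_\alpha\in F,
\]
where $\sum_\alpha\lambda_\alpha^ju_\alpha=0$ and $0^0=1$. Then every dense set on which $g'$ is defined has a dense subset on which $g'$ has degree at most $j-1$.
\end{lemma}

\begin{proof}
We may assume the $u_\alpha$ are pure tensors, and view them as diagonal maps of $F^n$. Choose a finite list of $\mu\in\Q^n$ with signs $\epsilon_\mu$ such that $\sum_\mu\epsilon_\mu\mu^{\be}=1_{\be=(1,\dots,1)}$ for $|\be|\le n+j$. This is possible by interpolating, clearing denominators and rescaling the first coordinate. Put
\[
\theta'(\tau,t)=\prod_{\alpha,\mu}\theta^{\epsilon_\mu}(\lambda_\alpha\tau+c_\alpha,\ \mu u_\alpha t+w_{\alpha\mu}).
\]
The same product of witnesses lies in $g'(\tau)$. Its inner product with $\theta'(\tau,\cdot)$, averaged over $w$, is a product of large numbers. So for some $w$, $\theta'$ carries $g'$ on a dense subset.

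Let $\sigma=[\theta]$. By Lemma \ref{lem:polar}, $\theta'$ lies in the symbol
\[
\frac1{j!}\sum_\alpha\lambda_\alpha^j\,\sigma(\tau,\dots,\tau,u_{\alpha,1}t_1,\dots,u_{\alpha,n}t_n),
\]
where each variable denotes the projection onto its coordinate axis. This vanishes by multilinearity. Hence $\theta'\in\cN_{n+j-1}$.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $g_1,\dots,g_q\colon E\to\cM_n$ have finite degree, and let $a_1,\dots,a_q\in[n]$. If $A\in\cM_n$ satisfies $\sum_\beta\tau_{(a_\beta)}g_\beta(\tau)=A$ for all $\tau\in E$, then $A=0$.
\end{lemma}

\begin{proof}
Write $\bg=(g_\beta)$ and $\langle\bg,x\rangle=\sum_\beta x_{(a_\beta)}g_\beta$. We induct on a common bound $j$ for the degrees, the case $j=-1$ being trivial. Shrink $E$ so that each $g_\beta$ is carried by a character of order $n+j$.

Let $\Delta_h$ denote the additive difference operator. By $j+1$ rounds of Lemma \ref{lem:comb}, there is a dense set of cubes $(b;h_0,\dots,h_j)$ with vertices in $E$ and $\Delta_{h_0}\cdots\Delta_{h_j}\bg(b)=0$. Fix $b$ so that the set $S$ of such $h$ is dense. Put $\varphi(x_1,\dots,x_j)=\Delta_{x_1}\cdots\Delta_{x_j}\bg(b)$. Differencing $\langle\bg(\tau),\tau\rangle=A$ over a cube gives
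\begin{equation}\label{eq:leibniz}
\sum_{l=0}^j\big\langle\varphi(h_0,\dots,\widehat{h_l},\dots,h_j),\,h_l\big\rangle=0\qquad(h\in S).
\end{equation}

We would like to put every $h_l=\tau$, but $S$ may miss the diagonal. Instead, for $z\in F\setminus\{0\}$ define $u_r\in R_n$ by
\[
\prod_{a=1}^n\big(1-X/z_{(a)}\big)=1+\sum_{r=1}^nu_rX^r.
\]
For $c,y_1,\dots,y_n\in F$, consider the formal $R_n$-linear combination of points
\[
w(\tau)=[\tau+c]+\sum_{r=1}^nu_r\big([y_r+cz^r]-[y_r]\big).
\]
Setting $X=z_{(a)}$ shows that the linear extension of $x\mapsto x_{(a)}$ sends $w(\tau)$ to $\tau_{(a)}$, for every $a$.

Let $S'\subseteq F$ have density $\rho$, fix $\tau$, and choose $c,z,y$ at random. Then all $2n+1$ points of $w(\tau)$ lie in $S'$ with probability at least $\rho^{2n+1}-O(p^{-1/2})$. Indeed, for $c\ne0$, Weil's bound gives
\[
\E_z\prod_{r=1}^n\sum_\xi|\widehat{1_{S'}}(\xi)|^2e_p(\xi cz^r)=\rho^{2n}+O(p^{-1/2}).
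\]
Apply this with Jensen's inequality in each coordinate of $S$ in turn. For independent $w_0,\dots,w_j$, the product of the point sets of $w_0(\tau),\dots,w_j(\tau)$ lies in $S$ with large probability. Fix the random choices so that this holds for a dense set of $\tau\in E$.

For such $\tau$, extend $\varphi$ multilinearly over $R_n$ and put
\[
\bg'(\tau)=\frac1{(j+1)!}\sum_{l=0}^j\varphi\big(w_0(\tau),\dots,\widehat{w_l(\tau)},\dots,w_j(\tau)\big).
\]
By \eqref{eq:leibniz}, $\langle\bg'(\tau),\tau\rangle=0$.

Expand $\bg'$ as $\sum_\alpha u'_\alpha\bg(\lambda_\alpha\tau+c_\alpha)$. A value of $\varphi$ contributes nothing to $\sum\lambda_\alpha^ju'_\alpha$ unless all $j$ of its arguments depend on $\tau$. There is one such value for each $l$, and it contributes $j!/(j+1)!$. So $\sum\lambda_\alpha^ju'_\alpha=1$. By Lemma \ref{lem:comb}, $\bg-\bg'$ has degree at most $j-1$ on a dense set, where it satisfies $\langle(\bg-\bg')(\tau),\tau\rangle=A$. Induction gives $A=0$.
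\end{proof}

\subsection{Producing the relations}\label{sec:build}
As in \cite{Man1,Man2}, we duplicate an average repeatedly so as to perform rational arithmetic on the functions in it.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $Y_a$ have a coordinate $\eta_{a,S}\in F^2$ for each $S\subseteq[n]$ containing $a$, and let $Y=Y_1\times\dots\times Y_n$. Put
\[
Q_i(\eta)=\phi_i\Big(\sum_{S\ne\emptyset}\prod_{a\in S}\eta_{a,S}\Big),
\]
with coordinatewise products. The inner sum is uniform on $F^2$, so $\prod_i\chi_i\circ Q_i$ has large mean. Let $Q_{i,\be}$ be the component of $Q_i$ of degree $e_a$ in each $\eta_a$. Write $Q_{i,S}$ when $\be$ is the indicator of $S$. For every arc $v$ there is a rational linear substitution $\iota_v\colon F^n\to Y$ with $Q_{i,S}(\iota_vt)=\phi_{i,S}(v)t^S$.

\smallskip
\emph{Step 1: duplication.} We consider functions $W(d,\eta)$, where $d$ is a growing list of auxiliary variables. Fix $a$ and $e\ge2$. Choose a list of $\lambda_\beta\in\{1,2,3\}$ with signs $\epsilon_\beta$ such that
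\[
\sum\epsilon_\beta=\sum\epsilon_\beta\lambda_\beta^e=0,\qquad\sum\epsilon_\beta\lambda_\beta\ne0.
\]
Replace $W$ by the product over $\beta$ of $W^{\epsilon_\beta}$, with $\eta_a$ replaced by $d_\beta+\lambda_\beta\eta_a$ for new variables $d_\beta\in Y_a$. The average of this product over the $d_\beta$ is an even power of $|\E_{\eta_a}W|$. So the mean stays large.

Consider the same signed sum of substitutions acting on a tensor product of polynomials in $(d,\eta)$. If the total degree in $\eta_a$ is at most $e$, it becomes at most $e-1$, and the degrees in the other $\eta_b$ do not increase. Composing these operations over $e$ and $a$, we obtain an operation
\begin{equation}\label{eq:mix}
W\mapsto\prod_\alpha W^{\epsilon_\alpha}\big(d,\ L_\alpha(d')+\lambda_\alpha\eta\big),
\end{equation}
where the $L_\alpha$ are linear and $\lambda_\alpha\in\Z_{>0}^n$. It has three properties:
\begin{itemize}
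\item it preserves largeness of the mean;
\item it reduces tensors of any prescribed bounded degree to degree at most $1$ in every $\eta_a$;
\item its \emph{multiplier} $\sum_\alpha\epsilon_\alpha\prod_a\lambda_{\alpha,a}$ is non-zero.
\end{itemize}

\smallskip
\emph{Step 2: reduction to blocks.} An \emph{$i$-coordinate} is either a non-zero $Q_{i,\be}$, or a monomial in $(d,\eta)$ which involves $d$. These polynomials are linearly independent, and the substitutions in \eqref{eq:mix} preserve their rational span.

An \emph{$i$-block} is a function $\theta(Z_1,\dots,Z_m)$, where $m\le k$ and $\theta\in\cN_m(F^m)$ is tame, subject to the following conditions. There are disjoint sets $S_1,\dots,S_m\subseteq[n]$ such that $Z_l$ is a polynomial in $d$ and $(\eta_a)_{a\in S_l}$, affine in each $\eta_a$. If $S_l\ne\emptyset$, the leading part of $Z_l$ is a non-zero rational multiple of an $i$-coordinate. The operation \eqref{eq:mix} takes a block to a product of blocks.

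We claim that for $m=k,k-1,\dots,0$ there is a function of large mean
\[
W=(\text{a product of blocks})\cdot\prod_i\psi_i(Z^{(i)}),
\]
where $Z^{(i)}$ is a tuple in the span of the $i$-coordinates, and $\psi_i$ is a character of order $m$, or $1$ if $m=0$. For $m=k$ take $\prod\chi_i\circ Q_i$.

Given $W$ at stage $m\ge1$, apply \eqref{eq:mix}. Fix $i$, and drop it from the notation. The $\alpha$th copy of $Z$ is $Z^\alpha=A_\alpha Z'$, where $Z'$ is a list of $i$-coordinates and $A_\alpha$ is a rational matrix. Thus $\psi(Z)$ becomes $\psi'(Z')$, where $\psi'=\prod_\alpha\psi^{\epsilon_\alpha}\circ A_\alpha$.

Let $\sigma=[\psi]$. For $\bl=(l_1,\dots,l_m)$ write $z_{\bl}=(z_{l_1},\dots,z_{l_m})$. By Lemma \ref{lem:polar}, $\psi'$ lies in the symbol
\[
\sum_{\bl}z_{\bl}^*\sigma_{\bl},\qquad\sigma_{\bl}=\frac1{m!}\sum_{\bl'}c_{\bl\bl'}\,\sigma(h_1e_{l'_1},\dots,h_me_{l'_m})\in\cS_m(F^m).
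\]
Here $e_l$ denotes a basis vector, and $c_{\bl\bl'}$ is the coefficient of $Z'_{l_1}\otimes\dots\otimes Z'_{l_m}$ in $\sum_\alpha\epsilon_\alpha Z^\alpha_{l_1'}\otimes\dots\otimes Z^\alpha_{l_m'}$. By Step 1 we need only those $\bl$ for which this tensor has degree at most $1$ in every $\eta_a$.

For each such $\bl$ choose a non-negligible $b\in\sigma_{\bl}$ and put $\theta_{\bl}=\square b$. This is tame, and non-negligible by Lemma \ref{lem:module}(i). It lies in $\sigma_{\bl}$, because $\sigma_{\bl}$ vanishes when any variable is set to zero. By \eqref{eq:unit},
\[
\psi'(z)=\E_c\,\rho_c(z)\prod_{\bl}\theta_{\bl}(z_{\bl}+c_{\bl}),\qquad
\rho_c(z)=\psi'(z)\prod_{\bl}\frac{\ov{\theta_{\bl}(z_{\bl}+c_{\bl})}}{\|\theta_{\bl}\|_2^2}\in\cN_{m-1}.
\]
This holds at every point, so we may put $z=Z'$ and fix $c$. The factors $\theta_{\bl}$ become blocks. Proposition \ref{prop:char}(iii) lets us replace $\rho_c$ by a character of order $m-1$, and if $m=1$ we can replace it by $1$. Doing this for each $i$ proves the claim.

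\smallskip
\emph{Step 3: passing to symbols.} We now have a product of blocks with large mean. Write $d=\tau d^0$. Fix $d^0$, with non-zero coordinates, so that the mean over $\eta$ is large for all $\tau$ in a dense set $E\not\ni0$.

Blocks with $\bigcup S_l\ne[n]$ lie in $\cC$. In any other block $b$, the non-empty $S_l$ form a partition $\pi_b$ of $[n]$. For fixed $\tau$ we can write the block as $\theta_{b,\tau}\circ Z_{b,\tau}$. Here $\theta_{b,\tau}$ is the tame function obtained by fixing the arguments with $S_l=\emptyset$, and $Z_{b,\tau}$ is a substitution.

The coordinates of $Z_{b,\tau}$ are non-constant multi-affine functions of disjoint sets of variables. So its distribution has bounded density, and we can apply Proposition \ref{prop:box} to the blocks one after another. We obtain families $g_b\colon E\to\cM_{|\pi_b|}$ such that $\theta_{b,\tau}$ correlates with $g_b(\tau)$ and, by Lemma \ref{lem:group},
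\begin{equation}\label{eq:blocks}
\sum_bZ_{b,\tau}^*\,g_b(\tau)=0\qquad(\tau\in E).
\end{equation}
Apply $u\sum_vc_v\iota_v^*$ to this identity. By Lemma \ref{lem:subst} only leading parts matter. There are three kinds of term.

(a) Suppose $b$ is an $i$-block, no leading part of $Z_{b,\tau}$ involves $d$, and $|\pi_b|<k$. It contributes a rational multiple of $\kappa_{i,\pi_b}u\pi_b^*g_b(\tau)$. This is zero by hypothesis.

(b) Suppose no leading part involves $d$ and $|\pi_b|=k$. Such blocks are copies of blocks made at the stage $m=k$. At that stage there is one for each $i$ and each ordered partition $(S_1,\dots,S_k)$ with all $Q_{i,S_l}\ne0$. Its coefficient $c_{\bl\bl'}$ is the multiplier $\kappa$ of that stage. So its function $\theta_{\bl}$ is an eigenfunction with symbol $\kappa B_i/k!$ in $\cM_k$, and it correlates with no other symbol. Each later use of \eqref{eq:mix} multiplies the total contribution by its own multiplier. These terms therefore sum to a non-zero integer multiple of
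\[
A=u\sum_i\sum_{|\pi|=k}\kappa_{i,\pi}\pi^*B_i.
\]

(c) Suppose some leading part involves $d$, and so is divisible by $\tau$. Expand each $c_vu$ into pure tensors. The contribution is then a sum of terms $\tau_{(a)}g(\tau)$, where $g(\tau)$ is the pullback of $g_b(\tau)$ by a substitution $t\mapsto(\xi_l\tau^{e_l}t^{S_l})_l$, with $\xi_l\in F$ and $e_l\ge0$.

Terms with some $\xi_l=0$ vanish. Otherwise the substitution is equidistributed up to an error $O(1/p)$. So $g$ is carried by the composition of a member of $\cN_k$ with a polynomial map in $(\tau,t)$. By Lemma \ref{lem:pullback}, applied to the assembled witnesses, $g$ has finite degree on a dense subset of $E$.

Shrink $E$ in this way for each term of type (c). Lemma \ref{lem:zero} now gives $A=0$.
\end{proof}

\section{A construction proving Theorem \ref{thm:neg}}\label{sec:neg}

We return to ordinary primes $p\to\infty$. As in \cite[Section 5]{Man1}, we lift an identity to the integers on a dense set, and prove uniformity by averaging over a real frequency.

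Let $G_i=\sum_{\bj}g_{i,\bj}u^{\bj}$ be a relation of degree $k$ in $m$ variables, with integer coefficients and $\deg G_{i_0}=k$. Let $\{x\}\in(-p/2,p/2)$ be the integer representing $x\in\F_p$. Fix a small $\eps>0$. For $\alpha\in\F_p^m$ and $\vartheta\in\mathbb R/\Z$, put
\[
\Omega=\{u\in\F_p:|\{\alpha_cu^j\}|\le\eps p\text{ for }1\le c\le m,\ 1\le j\le k\},
\]
\[
f_i(u)=1_\Omega(u)\,e\Big(\vartheta\sum_{\bj}g_{i,\bj}\prod_{c=1}^m\{\alpha_cu^{j_c}\}\Big).
\]

Let $V$ be the rational span of the vectors $(\phi_i(z)^j)_{i,\,1\le j\le k}$, for $z\in\Q^2$. The relation says that the multilinear form $\sum_{i,\bj}g_{i,\bj}\prod_cv^{(c)}_{i,j_c}$ vanishes on $V^m$.

Suppose $z\in\F_p^2$ has every $\phi_i(z)\in\Omega$. For each $c$, the integer vector $(\{\alpha_c\phi_i(z)^j\})_{i,j}$ satisfies, modulo $p$, a fixed system of integer equations defining $V$. If $\eps$ is small enough, it satisfies them exactly. Hence $\prod_if_i(\phi_i(z))=1$.

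So $\Lambda_\Phi(f_0,\dots,f_\ell)$ is the probability that every $\phi_i(z)$ lies in $\Omega$. For fixed $z$ this asks each $\alpha_c$ to lie in a Bohr set of bounded rank and radius $\eps$. Therefore $\E_\alpha\Lambda_\Phi\gg1$.

Next let $V'$ be the real span of the vectors $v(x,h)=((x+\omega\cdot h)^j)_{\omega\in\{0,1\}^k,\,1\le j\le k}$. On $V'^m$ consider the multilinear form
\[
T=\sum_\omega(-1)^{|\omega|}\sum_{\bj}g_{i_0,\bj}\prod_cv^{(c)}_{\omega,j_c}.
\]
Its values include, up to sign, all $k$-fold differences of $G_{i_0}$. So $T\ne0$.

Averaging over $\alpha$ and $\vartheta$, we see that $\E\|f_{i_0}\|_{U^k}^{2^k}$ is the probability, for random $x,h,\alpha$ over $\F_p$, of the following event: the vectors $\{\alpha_cv(x,h)\}/p$ have all coordinates in $[-\eps,\eps]$ and form a zero of $T$.

A fixed integer vector not orthogonal to $V'$ is orthogonal to $v(x,h)$ modulo $p$ with probability $O(1/p)$. By Weyl's criterion, the $m$ vectors above are asymptotically independent and uniform on the torus that is the image of $V'$. For small $\eps$, the event is a closed null set for this limiting measure. Hence $\E\|f_{i_0}\|_{U^k}^{2^k}=o(1)$.

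By Markov's inequality, some $\alpha,\vartheta$ give $\Lambda_\Phi\gg1$ and $\|f_{i_0}\|_{U^k}=o(1)$. So the true complexity is at least $k$. This proves Theorem \ref{thm:neg}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{AS} D. Altman and M. Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.
\bibitem{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).
\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. 221 (2017).
\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).
\bibitem{GW} W. T. Gowers and J. Wolf, \emph{The true complexity of a system of linear equations}, Proc. Lond. Math. Soc. 100 (2010).
\bibitem{GR} R. L. Graham and B. L. Rothschild, \emph{Ramsey's theorem for $n$-parameter sets}, Trans. Amer. Math. Soc. 159 (1971).
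\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{Kuc1} B. Kuca, \emph{Further bounds in the polynomial Szemer\'edi theorem over finite fields}, Acta Arith. 198 (2021).
\bibitem{Kuc2} B. Kuca, \emph{True complexity of polynomial progressions in finite fields}, arXiv:2001.05220.
\bibitem{Kuc3} B. Kuca, \emph{On several notions of complexity of polynomial progressions}, arXiv:2104.07339.
\bibitem{Kuc4} B. Kuca, \emph{Multidimensional polynomial patterns over finite fields: bounds, counting estimates and Gowers norm control}, Adv. Math. 448 (2024).
\bibitem{Len} J. Leng, \emph{A quantitative bound for Szemer\'edi's theorem for a complexity one polynomial progression over $\Z/N\Z$}, arXiv:2205.05540.
\bibitem{Man1} F. Manners, \emph{Good bounds in certain systems of true complexity one}, Discrete Anal. 2018:21.
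\bibitem{Man2} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, arXiv:2109.05731.
\bibitem{Pel} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019).
\bibitem{Pel2} S. Peluse, \emph{Finite field models in arithmetic combinatorics -- twenty years on}, arXiv:2312.08100.
\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).
\bibitem{Sze} B. Szegedy, \emph{On higher order Fourier analysis}, arXiv:1203.2260.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\end{thebibliography}

\end{document}
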